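\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{quest}{Question}
\newcommand{\Y}{\mathrm Y}
\newcommand{\X}{\mathbb X}
\newcommand{\ee}{\mathbf e}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{Growth asymptotics of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every statistically convex-cocompact action of an acylindrically hyperbolic group has purely exponential growth, whether or not it has a contracting element. Moreover, the orbit counting function is asymptotic in mean to an exponential times an almost periodic function. For word metrics the factor is periodic: with respect to any finite generating set, the sphere of radius $n$ has $(c_{n\bmod p}+o(1))\lambda^n$ elements. This applies to mapping class groups and to $\mathrm{Out}(F_n)$, and answers a question of Ding and Yang. The starting point is that an acylindrically hyperbolic group is a finite union of two-sided translates of one free semigroup.
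\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let a group $G$ act by isometries on a metric space $(\Y,d)$ with basepoint $o$, and put
$$|g|=d(o,go),\qquad B(t)=\{g\in G:|g|\le t\}.$$
The action is \emph{proper} if every $B(t)$ is finite. The \emph{critical exponent} of $A\subset G$ is $\omega(A)=\limsup_{t\to\infty}t^{-1}\log\sharp(A\cap B(t))$. We always assume $\omega(G)<\infty$, and write $\lambda=\exp\omega(G)$. The growth is \emph{purely exponential} if $\sharp B(t)\asymp\lambda^t$.

Coornaert \cite{Coor} proved that non-elementary hyperbolic groups have purely exponential growth. Yang \cite[Theorem B]{Yang} extended this to statistically convex-cocompact actions of non-elementary groups with a \emph{contracting element}. This is an element with a quasi-geodesic orbit onto which all disjoint balls have uniformly bounded nearest point projection. The hypothesis is sensitive to the metric. For instance, a pseudo-Anosov element need not be contracting in a Cayley graph \cite{RV}.

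The groups in Yang's theorem are all \emph{acylindrically hyperbolic} \cite{Sisto,Osin}: they admit a non-elementary acylindrical action on a hyperbolic space. This is a property of the abstract group. It holds for non-elementary relatively hyperbolic groups, for mapping class groups of closed surfaces of genus at least two, and for $\mathrm{Out}(F_n)$ with $n\ge2$. We are guided by two questions.

\begin{quest}
\begin{enumerate}
\item Can the contracting element be replaced by acylindrical hyperbolicity of $G$?
\item Is there an asymptotic formula behind the estimate $\sharp B(t)\asymp\lambda^t$?
\end{enumerate}
\end{quest}

\subsection{A free semigroup of finite index}
For a given action with a contracting element, \cite[Theorem A]{Yang} provides quasi-convex free semigroups whose exponents approach $\omega(G)$. If one gives up quasi-convexity, a single free semigroup attains $\omega(G)$ for all proper actions at once.

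\begin{mainthm}[free semigroup]\label{A}
Every acylindrically hyperbolic group $G$ contains a free submonoid $\Sigma$, of rank at least two and possibly infinite, and a finite set $F$ such that $G=F\,\Sigma\,F$.
\end{mainthm}

\subsection{Statistically convex-cocompact actions}
Suppose that $\Y$ is a proper geodesic space. Let $\mathcal O_M$ consist of those $g\in G$ for which some geodesic joins the closed $M$-balls about $o$ and $go$ and has interior disjoint from the closed neighborhood $N_M(Go)$. Following \cite{Yang}, a proper action on $\Y$ is \emph{statistically convex-cocompact} (SCC) if $\omega(\mathcal O_M)<\omega(G)$ for some $M>0$. For groups of exponential growth this includes all cocompact actions, and so all word metrics.

\begin{mainthm}[exponential growth]\label{B}
Let an acylindrically hyperbolic group $G$ act properly on a metric space.
\begin{enumerate}
\item The upper limit defining $\omega(G)$ is a limit, and $\sharp B(t)\prec\lambda^t$.
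\item If the action is SCC, then $\sharp B(t)\asymp\lambda^t$ for $t\ge0$.
\end{enumerate}
\end{mainthm}

\begin{rem}
Since $\lambda>1$, the same estimates follow for annuli of large fixed width. Thus this is \cite[Theorem B]{Yang} without the contracting element.

The closest results for word metrics are the following. Schesler \cite{Sch} bounded the multiplicity of a concatenation map by a linear function, and deduced that certain relative growth rates are limits. Ding and Yang \cite{DY1} proved $\sharp B(n)\prec n^d\lambda^n$ for mapping class groups, and asked whether the growth is purely exponential. The problem for general acylindrically hyperbolic groups is recorded as open in \cite{DY2}.
\end{rem}

Ding and Yang \cite{DY2} proved that, for a word metric on an acylindrically hyperbolic group, the number of conjugacy classes meeting $B(n)$ is comparable to $\sharp B(n)/n$. They deduced that the conjugacy growth series is transcendental whenever the growth is purely exponential. Combining their results, which we use nowhere else, with Theorem \ref{B} gives a statement conjectured by Antol\'in and Ciobanu \cite{AC}.

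\begin{cor}
For every finite symmetric generating set of an acylindrically hyperbolic group, the number of conjugacy classes meeting $B(n)$ is $\asymp\lambda^n/n$, and the conjugacy growth series is transcendental over $\mathbb Q(z)$.
\end{cor}

Our main result answers the second question. A bounded measurable function on $\mathbb R$ is \emph{almost periodic} (in the sense of Stepanov) if its translates form a totally bounded set for the norm $\sup_{T\in\mathbb R}\int_T^{T+1}|\cdot|$.

\begin{mainthm}[asymptotics]\label{C}
Let $G$ be acylindrically hyperbolic.
\begin{enumerate}
\item For every SCC action of $G$ there is an almost periodic function $c$, bounded away from $0$ and $\infty$, such that
$$\lim_{T\to\infty}\int_T^{T+1}\big|\lambda^{-t}\,\sharp B(t)-c(t)\big|\,dt=0.$$
\item For every finite symmetric generating set of $G$ there are an integer $p\ge1$ and constants $c_0,\dots,c_{p-1}\ge1$ such that the spheres of the word metric satisfy
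$$\sharp\Sp(n)=(c_{n\bmod p}+o(1))\,\lambda^n.$$
\end{enumerate}
\end{mainthm}

\begin{rem}
For hyperbolic groups, Assertion (2) follows from Cannon's automaton \cite{Can}, Coornaert's estimate and Perron--Frobenius theory. No such automaton is available in general.

Asymptotic formulas with \emph{constant} $c$ come from mixing of a geodesic flow. They are known for closed negatively curved manifolds \cite{Mar} and Teichm\"uller space \cite{ABEM}. Under suitable finiteness and non-arithmeticity hypotheses, they are also known for CAT($-1$) spaces \cite{Rob}, rank one CAT(0) spaces \cite{Link} and strongly hyperbolic metrics \cite{Cant}. In those settings these results are more precise than Assertion (1). For general spaces, Assertion (1) appears to be new even when there is a contracting element.
\end{rem}

The oscillating factors are needed. The group $\mathbb Z/2*\mathbb Z/3$, generated by its factors, has $\sharp\Sp(2k)=2\cdot2^k$ and $\sharp\Sp(2k+1)=3\cdot2^k$ for $k\ge1$, so one cannot always take $p=1$. In \S\ref{S7} we construct a cocompact action of a free group for which $c$ is not periodic.

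\subsection{Tools: counting extensions and generic factorizations}
The extension lemma of \cite{Yang} makes $gfh$ almost geodesic for some $f$ in a fixed finite set. Its role is played here by a purely combinatorial fact, Lemma \ref{code}. In the group it reads
\begin{equation}\label{ext}
\sharp(A\,F'A')\succ\sharp A\cdot\sharp A'\qquad\text{for all finite }A,A'\subset G,
\end{equation}
where $F'$ is a fixed finite set. Without $F'$, a loss linear in the radii of the sets is unavoidable \cite{SY}. The proof counts the leaves of a finite tree. It is close in spirit to the ``magic lemma'' of Benjamini and Schramm, as used in percolation in \cite{Hut,CS}.

The second tool, Proposition \ref{fact}, says that for most pairs $(g,h)\in B(m)\times B(n)$ the product $gh$ determines $g$ up to a bounded error, uniformly in $m$ and $n$.

\subsection*{The structure of this paper}
Theorems \ref{A} and \ref{B} are proved in \S\ref{S2} and \S\ref{S3}. Generic factorizations are studied in \S\ref{S4}. The two parts of Theorem \ref{C} occupy \S\ref{S5} and \S\ref{S6}, and \S\ref{S7} contains the example.

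\section{A free semigroup of finite index}\label{S2}
\subsection{Notations and conventions}
From now on $G$ is acylindrically hyperbolic. We write $f\prec g$ if $f\le Cg$ for a constant $C$ depending only on the action and on the choices made once and for all, and $f\asymp g$ if $f\prec g\prec f$.

Our only geometric input is the following known statement.

\begin{prop}[\cite{BBF,DGO,BBFS}]
There are an infinite set $\X$ with a transitive $G$-action, a constant $\theta>0$, and a $G$-invariant family of functions $d_V:(\X\setminus\{V\})^2\to[0,\infty)$, $V\in\X$, which are symmetric, satisfy the triangle inequality, and have the following properties.
\begin{enumerate}
\item[(P1)] $d_V(X,X)\le\theta$, and $\{V:d_V(X,Z)>\theta\}$ is finite for all $X,Z$.
\item[(P2)] If $d_V(X,Z)>\theta$, then $d_Z(X,W)=d_Z(V,W)$ for all $W\ne Z$.
\item[(P3)] If $X\ne V$, the stabilizers $G_X,G_V$ have finite intersection, and $d_V(X,gX)$ is unbounded as $g$ ranges over $G_V$.
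\end{enumerate}
\end{prop}

To obtain it, take a loxodromic element of a non-elementary acylindrical action on a hyperbolic space, and let $E$ be the maximal virtually cyclic subgroup containing it. Let $\X\cong G/E$ be the set of translates of an $E$-orbit. Nearest point projections between these quasi-lines satisfy the projection axioms of \cite{BBF}, and $E$ is almost malnormal; see also \cite{DGO}. This gives (P3). By \cite[Theorem 4.1]{BBFS}, a bounded equivariant change of the projections achieves (P1) and (P2).

\subsection{Standard paths}
Put $L=3\theta$ and $I(X,Z)=\{V\ne X,Z:d_V(X,Z)>L\}$. An \emph{edge} is an ordered pair $(X,Z)$ with $X\ne Z$ and $I(X,Z)=\emptyset$. A sequence $X_0,\dots,X_n$ is a \emph{standard path} if each $(X_{i-1},X_i)$ is an edge and
$$d_{X_i}(X_{i-1},X_{i+1})>L\qquad(0<i<n).$$
Induction using (P1) and (P2) shows that along a standard path
\begin{equation}\label{pen}
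X_i\ne X_0\quad\text{and}\quad d_{X_i}(X_0,\cdot)=d_{X_i}(X_{i-1},\cdot)\qquad(i\ge1).
\end{equation}
The next lemma is essentially contained in \cite[\S\S2--3]{BBFS}.

\begin{lem}\label{std}
\begin{enumerate}
\item Any $X,Z\in\X$ are joined by a unique standard path $[X,Z]$.
\item An edge lying on $[X,Z']$ and on $[X',Z]$ lies on $[X,Z]$.
\item Suppose that the edge $\alpha$ precedes the edge $\beta$ on $[X,Z]$, with at least two edges between them. Then for every $W\in\X$, either $\alpha\in[X,W]$ or $\beta\in[W,Z]$. In particular, all but at most three edges of $[X,Z]$ lie on $[X,W]$ or $[W,Z]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \cite[Proposition 2.3 and Lemma 3.1]{BBFS}, the set $I(X,Z)\cup\{X,Z\}$ can be ordered so as to form a standard path from $X$ to $Z$.

For uniqueness, let $V\ne W$ belong to $I(X,Z)$. One of $d_V(X,W)$ and $d_V(W,Z)$ exceeds $\theta$, so (P2) gives $W\in I(V,Z)\cup I(X,V)$. By \eqref{pen}, the interior vertices of a standard path $X_0,\dots,X_n$ belong to $I(X_0,X_n)$. Induction on $n$ now gives $I(X_0,X_n)=\{X_1,\dots,X_{n-1}\}$. The order is determined by $\sharp I(X_0,X_i)=i-1$.

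(2) Being standard is a condition on consecutive triples. So we may follow the first path up to the common edge and the second path afterwards.

(3) Write $\alpha=(X_{i-2},X_{i-1})$. If $W=X_i$, both conclusions hold. Otherwise one of $d_{X_i}(W,X_{i\pm1})$ exceeds $\theta$. For the sign $+$, (P2) gives $d_{X_{i+1}}(W,X_{i+2})>L$. By \eqref{pen}, the concatenation of $[W,X_{i+1}]$ and $[X_{i+1},Z]$ is standard, and it contains $\beta$. The sign $-$ gives $\alpha\in[X,W]$ in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Fix an edge $\ee=(O,O')$. Its stabilizer $K$ is finite by (P3). Define
$$\hat\Sigma=\{g\in G:[O,gO']\text{ has first edge }\ee\text{ and last edge }g\ee\}.$$
For $g\in\hat\Sigma$ we call $[O,gO']$ the \emph{path of $g$}. Gluing the path of $g$ to the $g$-translate of the path of $h$ along $g\ee$ gives the path of $gh$. So $\hat\Sigma$ is a monoid containing $K$.

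Call $g\in\hat\Sigma$ \emph{prime} if its path contains exactly two edges of the orbit $G\ee$. Let $P$ contain one element of each coset $gK$ with $g$ prime, and let $\Sigma$ be the monoid generated by $P$. For $p_i\in P$, the edges of $G\ee$ on the path of $p_1\cdots p_k$ are exactly
$$\ee,\quad p_1\ee,\quad p_1p_2\ee,\quad\dots,\quad p_1\cdots p_k\ee,$$
in this order. This list determines $p_1,p_2,\dots$ successively, so $\Sigma$ is free with basis $P$. Conversely, the edges of $G\ee$ on the path of any $g\in\hat\Sigma$ form such a list. Hence $\hat\Sigma=\Sigma K$.

By (P3), choose $f\in G_O$ and $f'\in G_{O'}$ with $d_O(O',fO')>2L$ and $d_{O'}(O,f'O)>2L$. Suppose that $gO\ne O'$. The triangle inequality provides $x\in\{1,f'\}$ and $y\in\{1,f\}$ such that
$$d_{O'}(xO,gO)>L,\qquad d_{gO}(O',gyO')>L.$$
By \eqref{pen}, the edge $x\ee$, the path $[O',gO]$ and the edge $gy\ee$ form a standard path. Thus $x^{-1}gy\in\Sigma K$. If $gO=O'$, the same argument applies to $gf'$, because $f'O\ne O$. So $G=F\Sigma F$ for a finite set $F$, which we take to contain $K\cup Kf^{-1}$.

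If $\sharp P\le1$, then $G$ is covered by finitely many cosets of cyclic subgroups. It is then virtually cyclic by Neumann's lemma \cite{Neu}, a contradiction. \qed

\medskip
We keep this notation and regard elements of $\Sigma$ as words in the letters $P$. Let $H$ be the set of $Z\in\X$ such that $[O,Z]$ begins with $\ee$. If $hO\in H$, then as above $[O,hO]$ can be prolonged by $h\ee$ or by $hf\ee$, so $h\in\Sigma F$. Therefore
\begin{equation}\label{cone}
\{h\in G:hO\in\sigma H\}\subset\sigma\Sigma F\qquad(\sigma\in\Sigma).
\end{equation}

\section{Purely exponential growth}\label{S3}
Fix distinct letters $a,b\in P$. A \emph{prefix code} is a set $U$ of nonempty words, none of which is a prefix of another. For such $U$, multiplication $U\times\Sigma\to\Sigma$ is injective.

\begin{lem}\label{code}
For every finite nonempty $A\subset\Sigma$, the set $Aa\cup Ab$ contains a prefix code with more than $\sharp A$ elements.
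\end{lem}
\begin{proof}
The prefixes of the words in $Aa\cup Ab$ form a finite rooted tree. Each element of $A$ has at least two children, so there are more than $\sharp A$ leaves. The leaves lie in $Aa\cup Ab$ and form a prefix code.
\end{proof}

Together with Theorem \ref{A}, this gives \eqref{ext} for $F'=F^{-1}\{a,b\}F^{-1}$.

\subsection{The upper bound}
Put $\Sigma(t)=\Sigma\cap B(t)$, and choose $\kappa\ge1$ with $F\cup\{a,b\}\subset B(\kappa)$. Theorem \ref{A} gives
\begin{equation}\label{dense}
\sharp B(t)\le(\sharp F)^2\,\sharp\Sigma(t+2\kappa).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(1)]
Let $t\ge0$. By \eqref{dense} and Lemma \ref{code}, there is a prefix code $U\subset\Sigma(t+3\kappa)$ with $\sharp U\ge\max\{2,\sharp B(t)/(\sharp F)^2\}$. The products of $k$ elements of $U$ are distinct, so $\sharp B(s)\ge(\sharp U)^{\lfloor s/(t+3\kappa)\rfloor}$. Hence $\omega_-=\liminf_s s^{-1}\log\sharp B(s)$ is positive, and
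$$\sharp B(t)\le(\sharp F)^2\exp\big(\omega_-(t+3\kappa)\big).$$
This implies both $\omega(G)=\omega_-$ and the upper bound.
\end{proof}

Thus the function $\phi(t)=\lambda^{-t}\sharp B(t)$, which vanishes for $t<0$, is bounded.

\subsection{The lower bound}
Assume that the action is SCC. We cut geodesics at their excursions, as in \cite{DPPS} and \cite[\S4.1]{Yang}. Choose $0<\eta<\omega(G)$ with $\sharp(\mathcal O_M\cap B(t))\prec\lambda^te^{-\eta t}$. For each $y\in G$, fix a unit speed geodesic $\gamma_y$ from $o$ to $yo$.

Let $m,n\ge0$ and $m\le|y|\le m+n$. Let $j',k'\ge0$ be minimal such that $\gamma_y(m-j')$ and $\gamma_y(m+k')$ lie in $N_M(Go)$, and let $j,k$ be their integer parts. Choosing orbit points within $M$ of these two points, we write $y=gwh$ with $d(go,\gamma_y(m-j'))\le M$, $w\in\mathcal O_M\cup\{1\}$, and
$$|g|\le m-j+M,\qquad|w|\le j+k+2M+2,\qquad|h|\le n-k+M.$$
So the number of $y$ with given $j,k$ is
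\begin{equation}\label{exc}
\prec\lambda^{m+n}e^{-\eta(j+k)}\phi(m-j+M)\,\phi(n-k+M).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Put $\psi(t)=\sum_{j\ge0}e^{-\eta j}\phi(t-j+M)$. Sum \eqref{exc} over $j,k$ and add the elements with $|y|<m$. This gives a constant $C\ge\sup\phi$ such that
$$\phi(m+n)\le C\psi(m)\psi(n)+C\lambda^{-n}\qquad(m,n\ge0).$$
Suppose that $\liminf_{t\to\infty}\phi(t)=0$. Since $\phi(t-j)\le\min\{C,\lambda^j\phi(t)\}$, dominated convergence gives $\liminf_{t\to\infty}\psi(t)=0$. Fix $m\ge M$ with $C\psi(m)\sum_{j\ge0}e^{-\eta j/2}\le1/4$, and then $0<\alpha\le\eta/2$ with $e^{\alpha m}\le2$.

Let $A_T=\sup_{t\le T}e^{\alpha t}\phi(t)$. If $n\ge0$ and $t=m+n\le T$, then $\psi(n)\le A_Te^{-\alpha n}\sum_{j\ge0}e^{-\eta j/2}$, and so
$$e^{\alpha t}\phi(t)\le A_T/2+2C.$$
This also holds for $t\le m$. Hence $A_T\le4C$ for all $T$. So $\phi$ decays exponentially, contrary to the definition of $\lambda$.
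\end{proof}

We shall need one more consequence of \eqref{exc}.

\begin{lem}\label{cut}
For every $\ep>0$ there is $J\ge0$ with the following property. For all $m,n\ge0$, all but $\ep\lambda^{m+n}$ elements $y\in B(m+n)$ can be written as $y=gh$ with $g\in B(m+J)$, $h\in B(n+J)$ and $d(go,\gamma_y)\le M$.
\end{lem}
\begin{proof}
If $|y|<m$, take $g=y$. Otherwise take $g$ as above, so that $|g^{-1}y|\le n+j+M+1$. By \eqref{exc}, the number of $y$ with $j\ge j_0$ is $\prec e^{-\eta j_0}\lambda^{m+n}$.
\end{proof}

\section{Generic factorizations}\label{S4}
In this section we assume only that the action is proper with purely exponential growth. By \eqref{dense}, we have $\sharp\Sigma(t)\asymp\lambda^t$ for $t\ge0$, and so $\sum_{u\in\Sigma}\lambda^{-|u|}=\infty$.

The \emph{upper density} of $A\subset G$ is $\delta(A)=\limsup_{t\to\infty}\lambda^{-t}\sharp(A\cap B(t))$. It is finitely subadditive, and $\delta(xAy)\le\lambda^{|x|+|y|}\delta(A)$. The corresponding lower limit is denoted by $\delta_-(A)$.

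\subsection{Cones have small density}
\begin{lem}\label{atom}
For every $\ep>0$ there are $k\ge1$ and a finite set $P_0\subset P$ such that $\delta(u\Sigma)<\ep$ for all $u\in P_0^k$, and $\delta(\Sigma\setminus P_0^{k+6}\Sigma)<\ep$.
\end{lem}
\begin{proof}
Let $\bar\Sigma$ be the set of finite and right-infinite words. Identifying a word with its set of finite prefixes makes $\bar\Sigma$ a compact subset of $\{0,1\}^\Sigma$, on which left multiplication is continuous. The sets $u\bar\Sigma\setminus uP'\bar\Sigma$, with $u\in\Sigma$ and $P'\subset P$ finite, form a base of the topology.

\begin{claim}
Every $\zeta\in\bar\Sigma$ has neighborhoods $V$ with $\delta(V\cap\Sigma)$ arbitrarily small.
\end{claim}

It suffices to prove this for $a\zeta$ or for $b\zeta$. These cannot both be periodic infinite words, as they differ only in the first letter. So we may assume that $\zeta$ is not of the form $www\cdots$ with $w\ne1$. Then $u\mapsto u\zeta$ is injective on $\Sigma$.

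Given a finite set $D\subset\Sigma$, choose a basic neighborhood $V=u_0\bar\Sigma\setminus u_0P'\bar\Sigma$ of $\zeta$ whose translates $uV$, $u\in D$, are disjoint. The set $V'=(V\cap\Sigma)\setminus\{u_0\}$ satisfies $V'\Sigma\subset V'$. Lemma \ref{code} therefore gives
$$\sharp(V'\cap B(t+\kappa+s))\ge\sharp(V'\cap B(t))\cdot\sharp\Sigma(s).$$
Letting $s\to\infty$ and then $t\to\infty$, we find $\delta_-(V')\succ\delta(V')$, with a constant independent of $V$. Hence
$$\delta(G)\ge\sum_{u\in D}\delta_-(uV')\succ\delta(V\cap\Sigma)\sum_{u\in D}\lambda^{-|u|}.$$
The last sum can be made arbitrarily large, which proves the claim.

Cover $\bar\Sigma$ by finitely many basic sets $u_i\bar\Sigma\setminus u_iP_i\bar\Sigma$ of upper density less than $\ep$. Let $k$ exceed the number of letters of every $u_i$. For each $u\in P^k$, the set $u\Sigma$ lies in a member of the cover. This gives the first assertion.

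By the claim for the empty word, $\delta(\Sigma\setminus P''\Sigma)$ is arbitrarily small for suitable finite $P''$. For finite sets $P'\subset P''$ we have
$$\Sigma\setminus(P'')^{l+1}\Sigma\ \subset\ \big(\Sigma\setminus(P')^l\Sigma\big)\cup(P')^l\big(\Sigma\setminus P''\Sigma\big).$$
The second assertion follows by induction on $l$.
\end{proof}

\begin{lem}\label{mark}
For every $\ep>0$ there are a finite set $Q\subset G$ and $n_0$ such that the following hold for $n\ge n_0$.
\begin{enumerate}
\item If $v\in\Sigma K\setminus Q$, at most $\ep\lambda^n$ elements $h\in B(n)$ satisfy $hO\in vH$.
\item For every $X\in\X$, all but $\ep\lambda^n$ elements $h\in B(n)$ satisfy $q\ee\in[X,hO]$ for some $q\in Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma \ref{atom} with a small enough constant, and put $\Omega=\Sigma\setminus P_0^{k+6}\Sigma$. For large $n$, each of the finitely many sets $F\Omega F$ and $Fu\Sigma F$, $u\in P_0^k$, then has at most $\ep\lambda^n/(\sharp F+2)$ elements in $B(n)$. Let
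$$Q=FP_0^{k+3}\cup\bigcup_{0\le l<k}P_0^lK.$$

(1) Write $v\in\sigma K$ with $\sigma\in\Sigma$, so that $vH=\sigma H$. As $v\notin Q$, the set $\sigma\Sigma$ lies in $\Omega$ or in some $u\Sigma$ with $u\in P_0^k$. Now use \eqref{cone}.

(2) Discard the elements of $F\Omega F$. Any other $h$ is $f_1\sigma f_2$, where $f_1,f_2\in F$ and $\sigma\in uww'\Sigma$ with $u\in P_0^k$ and $w,w'\in P_0^3$. Put $W=f_1^{-1}X$. We apply Lemma \ref{std}(3) twice to the path $[O,\sigma O']$.

First, either $u\ee\in[O,W]$ or $uw\ee\in[W,\sigma O']$. In the former case $u\ee$ is the $(k+1)$-st edge of $G\ee$ on $[O,W]$, so $u$ is determined by $f_1$ and $X$. We exclude this case by discarding at most $\sharp F$ of the sets $Fu\Sigma F$.

Second, either $uw\ee\in[O,\sigma f_2O]$ or $\sigma^{-1}uww'\ee\in[f_2O,O']$. Since $K$ is finite, the latter confines $h$ to a finite set independent of $X$. We discard it as well.

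For the remaining $h$, Lemma \ref{std}(2) gives $uw\ee\in[W,\sigma f_2O]$. That is, $f_1uw\,\ee\in[X,hO]$.
\end{proof}

\subsection{Uniqueness of factorizations}
\begin{lem}\label{uniq}
For every $\ep>0$ there is a finite set $Q\subset G$ with the following property. For all $m,n\ge0$ there is $\mathcal E\subset B(m)\times B(n)$ with $\sharp\mathcal E\le\ep\lambda^{m+n}$ such that $g^{-1}g'\in Q$ whenever $(g,h),(g',h')\in(B(m)\times B(n))\setminus\mathcal E$ and $gh=g'h'$.
\end{lem}
\begin{proof}
Let $Q_1,Q_2,Q_3$ be given by Lemma \ref{mark} for constants $\ep_1,\ep_2,\ep_3$ to be chosen in this order, and let $n_0$ serve for all three. If $n<n_0$, then $g^{-1}g'=hh'^{-1}\in B(2n_0)$. So assume $n\ge n_0$. Choose $r\ge0$ with $Q_1\subset B(r)$. Choose $k\ge1$ so that the path of each element of $Q_2\cap\Sigma K$ has at most $k$ edges.

Call $(g,h)$ \emph{marked} if $gq\ee\in[O,ghO]$ for some $q\in Q_1$. By Lemma \ref{mark}(2) with $X=g^{-1}O$, the number of unmarked pairs is $\prec\ep_1\lambda^{m+n}$. For each marked pair choose such a $q$ and set
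$$(x,z)=(gq,q^{-1}h)\in B(m+r)\times B(n+r).$$
This assignment is at most $\sharp Q_1$-to-one. Call $(x,z)$ \emph{exceptional} if, after $x\ee$, the path $[O,xzO]$ contains an edge $x'\ee$ with $x'\in B(m+r)$ and $x^{-1}x'\notin Q_3$. In that case $x^{-1}x'\in\Sigma K$ and $zO\in x^{-1}x'H$.

To count the exceptional pairs, consider the set of edges $\mathcal V=B(m+r)\,\ee$. Say that $x$ is a \emph{$j$-th ancestor} of $x'\in B(m+r)$ if $[O,x'O']$ ends with $x'\ee$, and $x\ee$ is the $j$-th edge of $\mathcal V$ met on going back from $x'\ee$ along this path. For each $j\ge1$, an element $x'$ has at most $\sharp K$ $j$-th ancestors.

In an exceptional pair, $x$ is a $j$-th ancestor of $x'$ for some $j\ge1$. If $j\le k$, we choose $x'$, then $x$, then $z$. By Lemma \ref{mark}(1), this leaves at most
$$\sharp B(m+r)\cdot k\,\sharp K\cdot\ep_3\lambda^{n+r}$$
possibilities. If $j>k$, then $x$ is a $k$-th ancestor of some $x''\in B(m+r)$ with $x''\ee\in[O,xzO]$. The path of $x^{-1}x''$ has more than $k$ edges, so $x^{-1}x''\notin Q_2$. The same count gives at most $\sharp B(m+r)\cdot\sharp K\cdot\ep_2\lambda^{n+r}$ possibilities.

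Let $\mathcal E$ consist of the unmarked pairs and the marked pairs with $(x,z)$ exceptional. Then
$$\sharp\mathcal E\prec\big(\ep_1+\sharp Q_1\,\lambda^{2r}(\ep_2+k\ep_3)\big)\lambda^{m+n}.$$
Here $Q_1$ and $r$ depend only on $\ep_1$, and $k$ only on $\ep_2$. So we can arrange $\sharp\mathcal E\le\ep\lambda^{m+n}$.

Finally, two pairs outside $\mathcal E$ with the same product give edges $x\ee$ and $x'\ee$ on one standard path. Neither pair is exceptional, so $x^{-1}x'\in K\cup Q_3\cup Q_3^{-1}$. Hence $g^{-1}g'\in Q_1(K\cup Q_3\cup Q_3^{-1})Q_1^{-1}$.
\end{proof}

\begin{prop}\label{fact}
For every $\ep>0$ there is a finite set $Q\ni1$ such that the following hold for all $m,n\ge0$.
\begin{enumerate}
\item For $D\subset G$, at most $\ep\lambda^{m+n}+\sharp Q\cdot\sharp D$ pairs in $B(m)\times B(n)$ have their product in $D$.
\item All but $\ep\lambda^{m+n}$ pairs $(g,h)\in B(m)\times B(n)$ satisfy
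$$\{v\in G:gv\in B(m),\ v^{-1}h\in B(n)\}\subset Q.$$
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{uniq} with $\ep/2$ to get $Q_1\ni1$ and $\mathcal E_1$. An element of $G$ is the product of at most $\sharp Q_1$ pairs outside $\mathcal E_1$. This proves (1) with $\ep/2$ and $Q_1$.

Apply the lemma again with $\ep/(2\sharp Q_1)$ to get $Q_2$ and $\mathcal E_2$, and let $D$ be the set of products of pairs in $\mathcal E_2$. At most $\ep\lambda^{m+n}$ pairs have their product in $D$, and all others satisfy (2) with $Q_2$. Take $Q=Q_1\cup Q_2$.
\end{proof}

\section{Almost periodic asymptotics}\label{S5}
Here the action is SCC, so \S\ref{S4} applies by Theorem \ref{B}. The idea is to approximate $\phi(m+n)$, uniformly in $m$ and $n$, by a finite sum of products $u(m)w(n)$.

\begin{prop}\label{finrank}
For every $\ep\in(0,1)$ there is a finite partition of $[0,\infty)$ such that, for $m,m'$ in the same part and all $n\ge0$,
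$$\phi(m+n)\le\lambda^{-(m'+n)}\,\sharp B(m'+n+\ep)+\ep.$$
\end{prop}
\begin{proof}
Put $\ep'=\ep/12$, and take $J$ from Lemma \ref{cut} for $\ep'$. Let $\mathcal P=B(m+J)\times B(n+J)$, and let $N(y)$ be the number of pairs in $\mathcal P$ with product $y$. The sum
$$\Phi(m,n,s)=\lambda^{-(m+n)}\sum_{(g,h)\in\mathcal P}\frac{\mathbf 1\{|gh|\le m+n+s\}}{N(gh)}$$
counts each product once. Hence
\begin{equation}\label{Phi}
\phi(m+n)\le\Phi(m,n,0)+\ep',\qquad\Phi(m,n,s)\le\lambda^{-(m+n)}\sharp B(m+n+s).
\end{equation}

\begin{claim}
There are a finite set $Q\ni1$ and $R>0$, independent of $m,n$, such that all but $5\ep'\lambda^{m+n}$ pairs $(g,h)\in\mathcal P$ satisfy the following.
\begin{enumerate}
\item[(a)] $N(gh)=\sharp(Q_g\cap Q^h)$, where $Q_g=\{v\in Q:|gv|\le m+J\}$ and $Q^h=\{v\in Q:|v^{-1}h|\le n+J\}$.
\item[(b)] $d(go,\gamma_{gh})\le R$.
\item[(c)] $|g|\ge m-R$.
\end{enumerate}
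\end{claim}

Take $Q$ from Proposition \ref{fact} for $\ep'\lambda^{-2J}$. Then (a) fails for at most $\ep'\lambda^{m+n}$ pairs.

For (b), apply Lemma \ref{cut} to the radii $m+J$ and $n+J$. We obtain $J'\ge J$, independent of $m,n$, and a set $D$ of size at most $\ep'\lambda^{m+n}/\sharp Q$, such that each $y\in B(m+n+2J)\setminus D$ equals $g'h'$ with
$$g'\in B(m+J'),\qquad h'\in B(n+J'),\qquad d(g'o,\gamma_y)\le M.$$
By Proposition \ref{fact}(1), at most $2\ep'\lambda^{m+n}$ pairs in $\mathcal P$ have their product in $D$. Now apply Proposition \ref{fact}(2) to the radii $m+J'$ and $n+J'$. For all but $\ep'\lambda^{m+n}$ of the other pairs, $g^{-1}g'$ lies in a fixed finite set. This gives (b) for large $R$.

Finally, (c) fails for at most $\sharp B(m-R)\cdot\sharp B(n+J)$ pairs, which is at most $\ep'\lambda^{m+n}$ for large $R$. The claim is proved.

As $\Y$ is proper, the closed $R$-ball about $o$ has a finite $\ep'$-dense subset $\Lambda$. For $m-R\le|g|\le m+J$ and $x\in\Lambda$, let $\beta_g(x)$ be $d(g^{-1}o,x)-m$ rounded up to a multiple of $\ep'$. Call $(Q_g,\beta_g)$ the \emph{type} of $g$ at radius $m$. Since $-2R\le\beta_g\le J+R+1$, the types range over a finite set independent of $m$.

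For a type $\tau=(Q_0,\beta)$, put $\rho(\tau,h)=\min_{x\in\Lambda}(\beta(x)+d(x,ho))$. If $g$ has type $\tau$ and (b) holds, then a geodesic from $g^{-1}o$ to $ho$ passes within $\ep'$ of $\Lambda$. So
$$|gh|\le m+\rho(\tau,h)\le|gh|+3\ep'.$$
Noting that $1\in Q_0\cap Q^h$, define the bounded functions
\begin{align*}
u_\tau(m)&=\lambda^{-m}\,\sharp\{g:g\text{ has type $\tau$ at radius }m\},\\
w_\tau(n)&=\lambda^{-n}\sum_{h\in B(n+J)}\frac{\mathbf 1\{\rho(\tau,h)\le n+3\ep'\}}{\sharp(Q_0\cap Q^h)}.
\end{align*}
Each pair excluded in the claim contributes at most $\lambda^{-(m+n)}$ to each expression below. Therefore
$$\Phi(m,n,0)-5\ep'\le\sum_\tau u_\tau(m)w_\tau(n)\le\Phi(m,n,3\ep')+5\ep'.$$
The vectors $(u_\tau(m))_\tau$ form a bounded set in a finite-dimensional space. So $[0,\infty)$ has a finite partition such that the middle sum changes by at most $\ep'$, for every $n$, when $m$ varies within one part. Together with \eqref{Phi}, this proves the proposition.
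\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
For a function $f$, write $f_m=f(m+\cdot)$ and
$$\|f\|=\sup_{T\ge0}\int_T^{T+1}|f|,\qquad\|f\|_*=\limsup_{T\to\infty}\int_T^{T+1}|f|.$$
We have
$$\int_T^{T+1}\lambda^{-t}\,\sharp\big(B(t+\ep)\setminus B(t)\big)\,dt\le\ep\lambda^{-T}\sharp B(T+2)\prec\ep.$$
So Proposition \ref{finrank}, used in both directions, gives $\|\phi_m-\phi_{m'}\|\prec\ep$ for $m,m'$ in the same part. Thus $\{\phi_m:m\ge0\}$ is totally bounded.

The rest is a classical argument going back to Fr\'echet \cite{Fre}. Choose $T_j$ such that $(\phi_{T_j})$ is Cauchy and $m_j=T_{j+1}-T_j\to\infty$. The seminorm $\|\cdot\|_*$ is translation invariant, so $\|\phi_{m_j}-\phi\|_*\to0$. Pass to a subsequence of $(m_j)$ along which $\phi_{m_j-k}$ converges in norm for every $k\in\mathbb N$. The limits fit together into a function $c$ on $\mathbb R$, which is bounded away from $0$ and $\infty$ by Theorem \ref{B}. Moreover,
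$$\|\phi-c\|_*\le\|\phi-\phi_{m_j}\|_*+\|\phi_{m_j}-c\|\longrightarrow0.$$
For $s,s'\ge0$ and $T\in\mathbb R$, passing to the limit gives $\int_T^{T+1}|c_s-c_{s'}|\le\|\phi_s-\phi_{s'}\|$. So the positive translates of $c$ are totally bounded for the Stepanov norm on $\mathbb R$. Any finite set of translates is isometric to a set of positive translates. Hence $c$ is almost periodic.
\end{proof}

\section{Periodic asymptotics for word metrics}\label{S6}
Now $\Y$ is the Cayley graph for a finite symmetric generating set, and $o=1$. Put $s_n=\lambda^{-n}\sharp\Sp(n)$. Submultiplicativity gives $s_n\ge1$, and Theorem \ref{B} gives $C_0=\sup_ns_n<\infty$. The missing ingredient is the following.

\begin{prop}\label{slow}
There is an integer $p\ge1$ such that $s_{n+p}-s_n\to0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{C}(2), assuming Proposition \ref{slow}]
For $n\in\mathbb N$ we have $\phi(n)=\sum_{j=0}^n\lambda^{-j}s_{n-j}$, so $\phi(n+p)-\phi(n)\to0$. Given $\ep\in(0,1)$, some part of the partition in Proposition \ref{finrank} contains infinitely many integers $m_0<m_1<\cdots$. As word lengths are integers,
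$$|\phi(l)-\phi(l-m_0+m_j)|\le\ep\qquad\text{for all $j$ and all integers }l\ge m_0.$$
If $l,l'\ge m_0$ are congruent modulo $p$, then $\phi(l-m_0+m_j)-\phi(l'-m_0+m_j)\to0$ as $j\to\infty$. Hence $|\phi(l)-\phi(l')|\le2\ep$. So $\phi(n)$ converges along each residue class, and so does $s_n=\phi(n)-\lambda^{-1}\phi(n-1)$.
\end{proof}

To prove Proposition \ref{slow}, we show that the limits of the counting measures on spheres lie in a finite-dimensional simplicial cone. Increasing the radius then permutes its extreme rays.

\subsection{Returns to a standard path}
Let $\Pi(g)=\{x\in G:x\ee\in[O,gO]\}$. By Lemma \ref{std}(3),
\begin{equation}\label{Pi}
\sharp\big(\Pi(gh)\setminus(\Pi(g)\cup g\Pi(h))\big)\le3\sharp K.
\end{equation}
So there is $A\ge3\sharp K$ with $\sharp\Pi(g)\le A|g|$ for all $g$. Statements like the next lemma, with exponential rates, are proved in \cite{DY2}. The weak form that we need has a short proof.

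\begin{lem}\label{ret}
For every $\ep>0$ there are $\beta,R>0$ with the following properties.
\begin{enumerate}
\item For large $k$, all but $\ep\lambda^k$ elements $g\in\Sp(k)$ satisfy $\sharp\Pi(g)\ge\beta k$.
\item Let $\gamma$ be an edge path of length at most $k$ in the Cayley graph, from $u$ to $g'$. For any $g\in G$, all but $\ep k+A(|u|+d(g,g')+2)$ elements of $\Pi(g)$ are within $R$ of a vertex of $\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $Q,n_0$ from Lemma \ref{mark} for $\ep/(2C_0)$, and let $k\ge2n_0$. For each $g\in\Sp(k)$ fix a geodesic $1=g_0,\dots,g_k=g$. Call an index $i\le k/2$ \emph{bad} for $g$ if $g_iQ\cap\Pi(g)=\emptyset$. By Lemma \ref{mark}(2) with $X=g_i^{-1}O$, each $i$ is bad for at most $\ep\lambda^k/2$ elements $g$. So, with at most $\ep\lambda^k$ exceptions, $g$ has at least $k/4$ indices that are not bad. An element of $G$ lies in at most $\sharp Q$ of the sets $g_iQ$. Take $\beta=1/(4\sharp Q)$.

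(2) Fix an integer $t\ge A/\ep$. Divide $\gamma$ at vertices $u=x_0,\dots,x_l=g'$ into $l\le k/t+1$ pieces of length at most $t$. By \eqref{Pi}, all but $A(l+1)$ elements of $\Pi(g)$ lie in
$$\Pi(u)\cup g'\Pi(g'^{-1}g)\cup\bigcup_{i<l}x_i\Pi(x_i^{-1}x_{i+1}).$$
Choose $R$ so that $\Pi(x)\subset B(R)$ for all $x\in B(t)$.
\end{proof}

\subsection{Limit measures}
Consider the space of $1$-Lipschitz functions $\xi:G\to\mathbb Z$, with the topology of pointwise convergence and the action of $G$ by left translation. The sets $\{\xi(x)=k\}$ are compact and open. Define the $G$-invariant measures
$$\nu_n=\lambda^{-n}\sum_{y\in G}\mathrm{Dirac}\big(d(\cdot,y)-n\big).$$
For a measure $\nu$ and $k\in\mathbb Z$, put $s(\nu,k)=\lambda^{-k}\nu\{\xi(1)=k\}$. Let $\mathsf T\nu$ be $\lambda^{-1}$ times the image of $\nu$ under $\xi\mapsto\xi-1$. Then
$$s(\nu_n,k)=s_{n+k},\qquad\mathsf T\nu_n=\nu_{n+1},\qquad s(\mathsf T\nu,k)=s(\nu,k+1).$$
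In particular, every subsequence of $(\nu_n)$ has a vaguely convergent subsequence.

Let $\mathcal C$ be the cone of $G$-invariant Borel measures that are dominated by a finite positive combination of limit points of $(\nu_n)$. It is preserved by $\mathsf T^{\pm1}$, and $s(\nu,\cdot)$ is bounded on $\mathbb Z$ for each $\nu\in\mathcal C$.

Order the generators. The \emph{descent ray} $\gamma_u^\xi$ starts at $u\in G$, and at each step follows the first generator that lowers $\xi$. For $\nu\in\mathcal C$, almost every $\xi$ has all its descent rays infinite. Indeed, the set of $\xi$ having a local minimum of value $k$ at $x$ is compact and open, and is $\nu_n$-null unless $k=-n$. Descent rays are geodesics, and two descent rays of $\xi$ that meet coincide afterwards.

\begin{lem}\label{close}
For $\nu\in\mathcal C$ and $u\in G$,
$$\lim_{k\to\infty}\nu\big\{\xi:\xi(1)=0,\ d(\gamma^\xi_1(k),\gamma^\xi_u(k))>\sqrt k\big\}=0.$$
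\end{lem}
\begin{proof}
We may assume that $\nu$ is a limit point of $(\nu_n)$. The set in question, where both rays are required to last $k$ steps, is compact and open. So it suffices to bound its $\nu_n$-measure for $n>k+|u|$.

If $\xi=d(\cdot,y)-n$ belongs to this set, the points $\gamma_1^\xi(k)$ and $\gamma_u^\xi(k)$ give two factorizations of $y$ in $B(k+|u|)\times B(n-k+|u|)$. Take $Q$ from Proposition \ref{fact} for a given $\ep$. Once $Q\subset B(\sqrt k)$, there are at most $\ep\lambda^{n+2|u|}$ such $y$.
\end{proof}

\begin{lem}\label{finite}
There is an upper bound for the size of a family of nonzero, pairwise singular measures in $\mathcal C$.
\end{lem}
\begin{proof}
Let $\mu_1,\dots,\mu_N$ be such a family. Following a descent ray for $k\ge0$ steps and using invariance, we get $s(\mu_i,j)\le C_0\,s(\mu_i,j-k)$. Hence $\sup s(\mu_i,\cdot)\le2C_0\,s(\mu_i,j)$ for all sufficiently negative $j$. After applying a common power of $\mathsf T$ and rescaling, we may assume that
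\begin{equation}\label{norm}
\mu_i\{\xi(1)=0\}=1,\qquad\mu_i\{\xi(x)=j\}\le2C_0\lambda^j\quad(x\in G,\ j\in\mathbb Z).
\end{equation}
Let $\mathbb P_i$ be the restriction of $\mu_i$ to $\{\xi(1)=0\}$. These probability measures are pairwise singular. So there are $r$ and disjoint sets $Z_i\subset\{\xi(1)=0\}$, each defined by a condition on $\xi|_{B(r)}$, with $\mathbb P_i(Z_i)\ge7/8$.

We now fix constants that do not depend on the family or on $r$. Take $\beta$ from Lemma \ref{ret}(1) for $\ep=1/(16C_0)$. Take $R_0$ from Lemma \ref{ret}(2) for $\ep=\beta/4$, and put $D=2\sharp B(R_0)$. Take $R$ from Lemma \ref{ret}(2) for $\ep=\beta/(4D)$. Call $x\in G$ a \emph{gate} for $\xi$ if every ray $\gamma_u^\xi$ with $u\in B(r)$ meets $xB(R)$.

\begin{claim}
For large $k$, with $\mathbb P_i$-probability at least $1/2$, the function $\xi$ lies in $Z_i$ and has at least $\beta k/2$ gates in $B(2k)$.
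\end{claim}

Put $\Pi=\Pi(\gamma_1^\xi(k))$ and consider the following conditions.
\begin{enumerate}
\item[(i)] $\xi\in Z_i$ and $\sharp\Pi\ge\beta k$.
\item[(ii)] $d(\gamma_1^\xi(k),\gamma_u^\xi(k))\le\sqrt k$ for all $u\in B(r)$.
\item[(iii)] If two rays from $B(r)$ meet, they do so within the first $\sqrt k$ steps of each.
\end{enumerate}
By \eqref{norm}, the point $\gamma_1^\xi(k)$ takes each value with probability at most $2C_0\lambda^{-k}$. So (i) has probability at least $3/4$ for large $k$. The probability of (ii) tends to $1$ by Lemma \ref{close}. So does that of (iii), which for each $\xi$ holds for all large $k$. It therefore suffices to count gates under (i)--(iii).

By Lemma \ref{ret}(2) and (ii), for large $k$ each ray from $B(r)$ comes within $R_0$ of at least half of the elements of $\Pi$. If $l$ of these rays are pairwise disjoint, then some ball $xB(R_0)$ meets at least $l/2$ of them, so $l\le D$. Thus the rays fall into at most $D$ classes under the relation of meeting.

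Choose one ray in each class, and consider its segment between the times $\lceil\sqrt k\rceil$ and $k$. By (iii), this segment lies on every ray of the class. By Lemma \ref{ret}(2), it comes within $R$ of all but $\beta k/(4D)+A(r+2\sqrt k+3)$ elements of $\Pi$. So for large $k$, at least $\beta k/2$ elements of $\Pi$ are within $R$ of all these segments. They are gates and lie in $B(k+r+R)\subset B(2k)$. The claim is proved.

If $x$ is a gate for $\xi$, then
\begin{equation}\label{gate}
\xi(u)=\min_{z\in xB(R)}\big(d(u,z)+\xi(z)\big)\qquad(u\in B(r)).
\end{equation}
There are at most $D'=3^{\sharp B(R)}$ possibilities for $\xi|_{xB(R)}$ up to an additive constant. Given $\xi(1)=0$, each possibility determines $\xi|_{B(r)}$. Hence a fixed $x$ is a gate for members of at most $D'$ of the sets $Z_i$.

Moreover, \eqref{gate} with $u=1$ gives $\xi(x)\le2R-|x|$. By \eqref{norm}, this event has $\mathbb P_i$-probability at most $C_1\lambda^{-|x|}$, where $C_1$ depends only on $C_0$, $R$ and $\lambda$. Summing over $i$ and $x$, we obtain
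$$\frac{N\beta k}4\le\sum_{x\in B(2k)}\sum_{i=1}^N\mathbb P_i\{\xi\in Z_i:x\text{ is a gate for }\xi\}\le D'C_1C_0(2k+1).$$
Letting $k\to\infty$ gives $N\le8D'C_1C_0/\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Take a family $\mu_1,\dots,\mu_N$ of maximal size in Lemma \ref{finite}. Each $\mu_i$ is ergodic, since its restrictions to invariant sets belong to $\mathcal C$.

Let $\nu\in\mathcal C$. Both parts of its Lebesgue decomposition with respect to $\sum\mu_i$ are invariant, so they belong to $\mathcal C$. The singular part vanishes by maximality. The density of the other part is invariant, hence $\mu_i$-almost everywhere constant for each $i$. Thus $\mathcal C$ is the simplicial cone spanned by the $\mu_i$.

The automorphism $\mathsf T$ permutes the extreme rays of $\mathcal C$. So $\mathsf T^p\mu_i=t_i\mu_i$ for some $p\ge1$ and $t_i>0$. Since $s(\mu_i,\cdot)$ is nonzero and bounded on $\mathbb Z$, we have $t_i=1$. Therefore $s(\nu,p)=s(\nu,0)$ for every limit point $\nu$ of $(\nu_n)$. This means that $s_{n+p}-s_n\to0$.
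\end{proof}

\section{Constructing an aperiodic SCC action}\label{S7}
\begin{prop}
The free group $F_2$ has a proper cocompact action on a proper geodesic space for which the function $c$ in Theorem \ref{C}(1) cannot be chosen periodic.
\end{prop}
\begin{proof}
Let $\mathcal T$ be the standard Cayley tree, and let $\vartheta$ be irrational. For each oriented edge $\alpha$ of $\mathcal T$, take a circle $C_\alpha=\mathbb R/\mathbb Z$. Whenever $\alpha\alpha'$ is a reduced path, attach a cylinder $[0,1]\times\mathbb R/\mathbb Z$ with the $\ell^1$-metric, gluing $(0,x)$ to $x\in C_\alpha$ and $(1,x)$ to $x+\vartheta\in C_{\alpha'}$. Finally, add the vertices of $\mathcal T$, and join $0\in C_\alpha$ to both endpoints of $\alpha$ by unit segments. The group acts properly and cocompactly on the resulting length space $\Y$. Let $o$ be the vertex $1$.

Collapsing the circle direction turns $\Y$ into a graph. If $g$ has word length $n\ge1$, this graph has exactly two edge paths of length $n+1$ from $o$ to $go$, one for each orientation of the geodesic in $\mathcal T$. All other edge paths have length at least $n+2$. Along the two shortest ones, the circle turns by $\pm(n-1)\vartheta$. Since the circle has diameter $1/2$,
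$$|g|=t_n:=n+1+\operatorname{dist}\big((n-1)\vartheta,\mathbb Z\big).$$
So $\lambda=3$ and $\|\phi-c\|_*=0$, where $c(t)=2\cdot3^{n-t}$ for $t_n\le t<t_{n+1}$ and $n\in\mathbb Z$.

If $\phi$ were also asymptotic to a function of period $T>0$, then $\|c_T-c\|_*=0$. Choose integers $m\to\infty$ with $m\vartheta\to0$ modulo $1$. Then $c_m\to c$ locally in $L^1$, so $c_T=c$ almost everywhere. Comparing jumps gives an integer $q\ge1$ with $t_{n+q}=t_n+T$ for all $n$. As $t_n-n$ is bounded, $T=q$. Taking $n=1$ yields $q\vartheta\in\mathbb Z$, a contradiction.
\end{proof}

\end{document}
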